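# Stability implies isoperimetry for radial log-subharmonic densities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a rotationally symmetric manifold with a radial log-subharmonic density, in which the weighted area of the centered spheres is nondecreasing. We prove that all centered balls are isoperimetric if and only if all centered spheres are stable. This is the generalized log-convex density conjecture under two side conditions, neither of which can be dropped. It contains Chambers' log-convex density theorem and the recent inequality of Fan, Li and Zhang for two power weights. It is new even for constant density. The inequality holds in every real dimension and over every fibre satisfying the Lévy–Gromov inequality. In particular, balls are isoperimetric in an orthant for a monomial weight times any nondecreasing radial log-convex density.

## 1. Introduction

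### 1.1. The question and previous results

Brock, Chiacchio and Mercaldo [BCM] proved that centered balls are isoperimetric in an orthant for the density $e^{c|x|^2}x_1^{k_1}\cdots x_N^{k_N}$, where $c,k_i\ge0$. Their theorem is one instance of a basic question: *for which metrics and densities are centered balls isoperimetric?*

A necessary condition is that the centered spheres be stable, meaning that their second variation of area at fixed volume is nonnegative. The generalized log-convex density conjecture (see [DHKPZ, §1]) asserted that in the rotationally symmetric setting this condition is also sufficient. Morgan [Mo] disproved it with a surface of revolution. The main positive results treat particular families or need stronger hypotheses. Below, a warped metric is written $dr^2+\varphi(r)^2g$.

* **Space forms.** Chambers [Ch] proved Brakke's conjecture [RCBM] for radial log-convex densities on $\mathbb R^N$. For hyperbolic space see Silini [Si] and Li–Xu [LX].
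* **Power weights.** Fan, Li and Zhang [FLZ] proved the conjecture of [ABCMP1] for perimeter weight $|x|^k$, $k\ge0$, and volume weight $|x|^l$ on $\mathbb R^N$. The planar case is due to McGillivray; see [FLZ].
* **Cones.** Cabré, Ros-Oton and Serra [CRS] treated homogeneous weights satisfying a concavity condition in convex cones. Monomial weights with particular radial factors appear in [BCM, ABCMP2, Pa].
* **Warped products.** Surfaces of decreasing curvature are treated in [BC, MHH1]. Bray and Morgan [BM] treat ends with $\varphi''\ge0$ and $0\le\varphi'<1$. Brendle's Alexandrov theorem [Br] assumes monotone scalar curvature, a third-order condition on $\varphi$; a weighted version is in [BX]. Guan, Li and Wang [GLW] assume $0\le\varphi'^2-\varphi\varphi''\le1$, but obtain the inequality only for radial graphs. Banerjee [Ba] records the necessity of $\varphi'^2-\varphi\varphi''\le1$ on Cartan–Hadamard models.

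### 1.2. Results

**Theorem 1.** *Let $n\ge1$. Give $\mathbb R^{n+1}$ a smooth complete rotationally symmetric metric $dr^2+\varphi(r)^2g_{\mathbb S^n}$, and a smooth radial density $e^\psi$ weighting both volume and perimeter. Assume that $\Delta\psi\ge0$ and that $A=\varphi^ne^\psi$ is nondecreasing. Then the following are equivalent:*

1. *every centered sphere is stable;*
2. *$(\log A)''+n\varphi^{-2}\ge0$ on $(0,\infty)$;*
3. *every centered ball has least perimeter among all measurable sets of its volume.*

Morgan's example has $\psi=0$, so the monotonicity of $A$ cannot be dropped. Proposition 12 shows that $\Delta\psi\ge0$ cannot be weakened to $\psi'\ge0$. Problems with different radial densities on volume and perimeter reduce to a single density by a conformal change of metric.

We prove a more general statement. On a Riemannian manifold, not necessarily complete, let $\mu$ be a measure with positive continuous density. The perimeter $P(E)$ is the infimum of $\liminf\int|\nabla f_i|\,d\mu$ over locally Lipschitz $f_i\to1_E$ in $L^1_{\rm loc}$. In an open cone this is the usual weighted relative perimeter.

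Let $n\ge1$ be **real**, and put $C_n^{-1}=\int_0^\pi\sin^{n-1}t\,dt$. Define $j:[0,1]\to[0,\infty)$ by $j(0)=j(1)=0$ and

$$m=C_n\int_0^\theta\sin^{n-1}t\,dt,\qquad j(m)=C_n\sin^{n-1}\theta\qquad(0<\theta<\pi).\tag{1.1}$$

The function $j$ is concave and lower semicontinuous, and $j'(m)=(n-1)\cot\theta$.

A weighted manifold $(\Sigma,g_\Sigma,\nu)$ with $\nu(\Sigma)=1$ *satisfies* $\mathrm{LG}_n$ if $P_\nu(X)\ge j(\nu(X))$ for every measurable $X\subset\Sigma$. The round sphere $\mathbb S^n$ is an example. By the Lévy–Gromov theorem, so is every closed connected $n$-manifold with $n\ge2$ and $\mathrm{Ric}\ge n-1$.

Let $\varphi>0$ be $C^2$ and let $\psi$ be locally Lipschitz on $(0,\infty)$. On $M=(0,\infty)\times\Sigma$ we use the metric $dr^2+\varphi^2g_\Sigma$ and the measure

$$d\mu=A(r)\,dr\,d\nu,\qquad A=\varphi^ne^\psi .$$

Put $B_R=\{r<R\}$, so that $P(B_R)=A(R)$. Our hypotheses, in the sense of distributions, are:

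* **(H1)** $A'\ge0$;
* **(H2)** $\varphi^n\psi'$ is nonnegative and nondecreasing;
* **(H3)** $(\log A)''+n\varphi^{-2}\ge0$.

**Theorem 2.** *Let $\Sigma$ satisfy $\mathrm{LG}_n$.*

*(a) Let $0<r_0<R<r_1$, and assume (H1)–(H3) on $(r_0,r_1)$. If $B_{r_0}\subset E\subset B_{r_1}$ and $\mu(E\setminus B_{r_0})\ge\mu(B_R\setminus B_{r_0})$, then $P(E)\ge P(B_R)$.*

*(b) Assume (H1)–(H3) on $(0,\infty)$ and $\varphi(0+)=0$. Then $P(E)\ge P(B_R)$ for every measurable $E$ with $\mu(E)=\mu(B_R)$.*

*(c) In (b), assume also that $n>1$, that $\varphi'>0$, and that there is no open interval on which both $\psi'=0$ and $\varphi'^2-\varphi\varphi''=1$. Then equality holds only if $E=B_R$ up to a null set.*

The intervals excluded in (c) are those on which $\varphi$ and $\psi$ are the data of an unweighted space form.

**Corollary 3 (no density).** *On a smooth complete manifold $(\mathbb R^{n+1},dr^2+\varphi^2g_{\mathbb S^n})$ with $\varphi'\ge0$, all centered balls are isoperimetric if and only if*
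$$\varphi'^2-\varphi\varphi''\le1 .$$

This characterizes, in particular, the Cartan–Hadamard models whose centered balls are isoperimetric. No monotonicity of the scalar curvature is needed. Likewise, for fibres of positive Ricci curvature, Theorem 2(a) removes from the inequality of [GLW] both the graph hypothesis and the lower bound $\varphi'^2-\varphi\varphi''\ge0$.

In the next two corollaries, $\mathcal C\subset\mathbb R^N$ is an open convex cone and $N\ge2$. The weight $w>0$ on $\mathcal C$ is homogeneous of degree $\alpha\ge0$, with $w^{1/\alpha}$ concave if $\alpha>0$ and $w$ constant if $\alpha=0$. We put $n=N+\alpha-1$. Monomials with nonnegative exponents are such weights on the orthant.

**Corollary 4 (log-convex densities in weighted cones).** *Let $\psi$ be convex and nondecreasing on $[0,\infty)$. The intersections of $\mathcal C$ with centered balls are isoperimetric relative to $\mathcal C$ for the density $w(x)e^{\psi(|x|)}$. They are the only isoperimetric sets if $n>1$ and $\psi$ is strictly increasing.*

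This contains the inequalities of [BCM] and [Ch], and that of [CRS] for the Euclidean norm.

**Corollary 5 (two power weights in weighted cones).** *Let $k>-n$ and*
$$0<l+1-k\le\min\Big\{\frac n{k+n},\frac{k+n}n\Big\}.$$
*The intersections of $\mathcal C$ with centered balls are isoperimetric relative to $\mathcal C$ for perimeter weight $|x|^kw$ and volume weight $|x|^lw$. They are the only isoperimetric sets if $n>1$ and $(k,l)\ne(0,0)$. For $k\ge0$, the upper bound is sharp whenever $\mathcal C$ and $w$ are invariant under translations in some direction.*

The case $\mathcal C=\mathbb R^N$, $w=1$, $k\ge0$ is the isoperimetric theorem of [FLZ]. It is the input for their solution of the symmetry problem for the $L^p$ Caffarelli–Kohn–Nirenberg inequalities.

### 1.3. The method

Symmetrization on the slices, as in [MHH2], reduces the problem to a curve. Like Chambers, we follow this curve from its outermost point. There are two new ingredients.

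The first is a monotone quantity on the part of the curve that is a radial graph. It is the classical flux of a Delaunay surface, corrected by a function of the slope. (For power weights, [FLZ] also use slope-dependent multipliers, in a Bochner argument.)

The second ingredient handles the rest of the curve, where the slack in (H3) enters the flux with the wrong sign. We **minimize over the set and the ambient geometry simultaneously**. At a joint minimizer the slack vanishes wherever it could do harm. Comparing geometries at equal sphere area is in the spirit of [BM].

For a function $f$ of one variable with locally bounded variation, we write $Df=f'\,dx+D^sf$, where $D^sf$ is the singular part.

## 2. A one-dimensional problem

For $m\in BV_{\rm loc}((0,\infty);[0,1])$ put

$$\mathcal A(m)=\int A\sqrt{m'^2+\varphi^{-2}j(m)^2}\,dr+\int A\,d|D^sm| .$$

This is the weighted total variation of the vector measure $(Dm,\varphi^{-1}j(m)\,dr)$. Hence

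$$\mathcal A(m)=\sup\Big\{\int\big(-m\xi'+\eta\,\varphi^{-1}j(m)\big)dr:\ \xi,\eta\in C_c^\infty,\ \eta\ge0,\ \xi^2+\eta^2\le A^2\Big\}.\tag{2.1}$$

**Lemma 6.** *Suppose $P(E)<\infty$. Let $E_r\subset\Sigma$ be the slice of $E$ at $r$, and let $m(r)=\nu(E_r)$. Then $m\in BV_{\rm loc}$ and $\mathcal A(m)\le P(E)$.*

*Proof.* Choose locally Lipschitz $f_i$ with $0\le f_i\le1$, $f_i\to1_E$ a.e., and $\int|\nabla f_i|\,d\mu\to P(E)$. For $\xi,\eta$ as in (2.1),
$$\int|\nabla f_i|\,d\mu\ge\iint\big(-\xi'f_i+\eta\,\varphi^{-1}|\nabla_\Sigma f_i|\big)\,d\nu\,dr .$$
For a.e. $r$ we have $\liminf\int|\nabla_\Sigma f_i|\,d\nu\ge P_\nu(E_r)\ge j(m(r))$. By Fatou's lemma, the supremum in (2.1) is at most $P(E)$. Taking $\eta=0$ shows that $m\in BV_{\rm loc}$. ∎

Fix $R$, and suppose for now that $A'/A$ is locally bounded away from zero. We use the variable $x$, which increases **inward**, and two scale-invariant functions:

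$$x=\frac1n\log\frac{A(R)}{A(r)},\qquad\omega=\frac{\varphi\psi'}n,\qquad u_0=\frac{\varphi A'}{nA}=\varphi'+\omega .\tag{2.2}$$

Then $dx=-u_0\,dr/\varphi$ and $\frac d{dx}\log\varphi=\omega/u_0-1$.

Hypothesis (H3) says that $\varphi\,\frac{du_0}{dr}\ge(u_0-\omega)u_0-1$. Hypothesis (H2) says that $\varphi^{n-1}\omega$ is nonnegative and nonincreasing in $x$. So in the variable $x$, the function $u=u_0$ satisfies

$$Du\le(u^{-1}-u+\omega)\,dx,\tag{2.3}$$
$$D\omega\le(n-1)(1-\omega/u)\,\omega\,dx .\tag{2.4}$$

The key point is that **(2.4) remains true when $u$ is increased and $\omega$ is kept fixed.** This suggests the following problem.

Fix an interval $J=(a,b)$ with $-\infty<a<0<b\le\infty$. Fix a function $\omega\ge0$ that is bounded on bounded subsets of $J$, and a constant $u_{\max}\in[1+\sup\omega,\infty]$.

* A *geometry* is a function $u:J\to(0,u_{\max}]$ satisfying (2.3) and (2.4), with $u$ and $1/u$ bounded on bounded subsets of $J$. We put
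$$\rho_u(x)=\exp\int_0^x\Big(\frac\omega u-1\Big),$$
and we also require $\int_Je^{-nx}\rho_u/u\,dx<\infty$. By (2.3) and (2.4), $u$ and $\omega$ have bounded variation on bounded subintervals.
* A *profile* is a function $m\in BV_{\rm loc}(\mathbb R;[0,1])$ with $m=0$ for $x<a$ and $m=1$ for $x>b$. The ball corresponds to $\chi=1_{(0,\infty)}$.

Define

$$\mathcal P(u,m)=\int_Je^{-nx}\sqrt{m'^2+u^{-2}j(m)^2}\,dx+\int_{\mathbb R}e^{-nx}\,d|D^sm|,$$
$$\mathcal V(u,m)=\int_Je^{-nx}\,\frac{\rho_u}u\,(m-\chi)\,dx .$$

For every $u$ we have $\mathcal P(u,\chi)=1$ and $\mathcal V(u,\chi)=0$. Under the change of variables (2.2),

$$\varphi=\varphi(R)\rho_{u_0},\qquad\mathcal A(m)=A(R)\,\mathcal P(u_0,m),\qquad\int A\,(m-1_{(0,R)})\,dr=A(R)\varphi(R)\,\mathcal V(u_0,m).\tag{2.5}$$

We also note:

$$\text{if } m\in\{0,1\}\text{ a.e.},\ m\ne\chi\text{ and }\mathcal V(u,m)\ge0,\text{ then }\mathcal P(u,m)>1.\tag{2.6}$$

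Indeed, such an $m$ must jump from $0$ to $1$ at some $x<0$.

Call $(u,m)$ *optimal* if $\mathcal V(u,m)\ge0$, $\mathcal P(u,m)<\infty$, and
$$\mathcal P(\tilde u,\tilde m)\ge\mathcal P(u,m)$$
for every geometry $\tilde u\ge u$ and every profile $\tilde m$ with $\mathcal V(\tilde u,\tilde m)\ge0$.

**Proposition 7.** *Let $(u,m)$ be optimal, with $m\ne\chi$. If $b=\infty$, assume that $n>1$ and that $\rho_u(x)\to0$ as $x\to\infty$. Then there is an open interval on which $\omega=0$ and equality holds in (2.3).*

Sections 3 and 4 prove this proposition. Throughout them, $(u,m)$ is as in its statement and $\rho=\rho_u$.

## 3. First variations

Let $O$ be the open set of points of $J$ at which both one-sided limits of $m$ lie in $(0,1)$. By (2.6), $O$ is nonempty. Call a nondegenerate compact interval $T\subset[a,b]$ *regular* if $m$ is essentially bounded away from $0$ and $1$ on $T$.

Fix a smooth $\zeta_0$ supported in the interior of a regular interval, with $\int e^{-nx}\rho\,\zeta_0/u\,dx=1$. Define $\Lambda$ by
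$$n\Lambda=\frac d{dt}\Big|_{t=0}\mathcal P(u,m+t\zeta_0).$$
Optimality gives $\Lambda\ge0$.

Let $(u_\varepsilon,m_\varepsilon)$, $\varepsilon\ge0$, be a variation of $(u,m)$ with $u_\varepsilon\ge u$. Suppose that $\mathcal P$ and $\mathcal V$, evaluated at $(u_\varepsilon,m_\varepsilon+t\zeta_0)$, are differentiable in $(\varepsilon,t)$ at $(0,0)$. Write a dot for $\partial_\varepsilon$ at $(0,0)$. For $\delta>0$, the choice $t=\varepsilon(\delta-\dot{\mathcal V})$ preserves the constraint when $\varepsilon$ is small. Letting $\delta\to0$ gives

$$\dot{\mathcal P}\ge n\Lambda\dot{\mathcal V}.\tag{3.1}$$

For the variations used below, differentiability follows from dominated convergence.

On $O$, let $\theta\in(0,\pi)$ correspond to $m$ by (1.1), and define almost everywhere

$$(c,s)=\frac{(m',\,j(m)/u)}{\sqrt{m'^2+j(m)^2/u^2}},\qquad Z=s\cot\theta,\qquad L=\Lambda\rho,\qquad Y=L-Z-uc .$$

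For a hypersurface of revolution, $c$ is the radial component of the outer normal, and $Y$ is proportional to the difference of the two principal curvatures.

### 3.1. Varying the set

**Lemma 8.** *On each regular interval $T$, the function $c$ has a Lipschitz representative, and*
$$uc'=nuc+(n-1)Z-nL=-Z-nY .\tag{3.2}$$
*Moreover $c\,D^sm=|D^sm|$ on $T$, endpoints included.*

*Proof.* Let $\zeta\in BV(\mathbb R)$ vanish outside $T$ and satisfy $D^s\zeta=\eta\,D^sm|_T$, where $\eta$ is the constant $0$ or $1$. Such $\zeta$ exist in both cases, since we may adjust the absolutely continuous part. Applying (3.1) to $m\pm\varepsilon\zeta$ gives
$$\int_Te^{-nx}\Big[c\zeta'+\frac{(n-1)Z-nL}u\,\zeta\Big]dx+\eta\int_Te^{-nx}\,d|D^sm|=0 .$$

The case $\eta=0$ gives $(e^{-nx}c)'=e^{-nx}((n-1)Z-nL)/u$ in distributions. The right side is bounded, so $c$ is Lipschitz and (3.2) holds.

In the case $\eta=1$, integration by parts now gives $\int_Te^{-nx}(d|D^sm|-c\,dD^sm)=0$. Since $|c|\le1$, the last assertion follows. ∎

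Since $s>0$ a.e. on $O$, the open set $\{x\in O:|c(x)|<1\}$ is nonempty. **Fix a component $I=(x_-,x_+)$ of this set.** By Lemma 8, $D^sm=0$ on $I$. Therefore $\theta,c,s,Z$ are locally Lipschitz on $I$, and

$$\theta'=\frac c{us}.\tag{3.3}$$

### 3.2. Varying the geometry

Put $\beta=\omega/u$. The slacks in (2.3) and (2.4) are the nonnegative measures
$$\tau=(u^{-1}-u+\omega)\,dx-Du,\qquad\sigma=(n-1)(1-\beta)\,\omega\,dx-D\omega .$$

**Lemma 9.** *The measure $\tau$ vanishes on the open set $\{x\in I:Z>L\}$.*

*Proof.* On this set we have $\theta<\pi/2$, so
$$nm\cos\theta\le nC_n\int_0^\theta\sin^{n-1}t\cos t\,dt=j(m)\sin\theta .$$
Consequently
$$nLm<nZm\le s\,j(m).\tag{3.4}$$

Let $[x_1,x_2]$ lie in this set. On $(x_1,x_2)$, let $\bar u$ solve
$$\bar u'=\bar u^{-1}-\bar u+\omega,\qquad\bar u(x_1+)=u(x_1+),$$
and put $\bar u=u$ elsewhere. By (2.3), $u$ is a subsolution of this equation. If $u_{\max}$ is finite, it is a supersolution. Hence $u\le\bar u\le u_{\max}$. The additional jump at $x_2$ is downward, so $\bar u$ satisfies (2.3) on $J$.

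In terms of $U=u^2$, condition (2.3) reads $DU\le2(1-U+\omega\sqrt U)\,dx$. The right side is concave in $U$. Therefore
$$u_\varepsilon=\sqrt{(1-\varepsilon)u^2+\varepsilon\bar u^2}\qquad(0\le\varepsilon\le1)$$
satisfies (2.3). Since $u_\varepsilon\ge u$, it also satisfies (2.4), and it is a geometry.

Let $h=-\partial_\varepsilon(1/u_\varepsilon)|_{\varepsilon=0}=(\bar u^2-u^2)/(2u^3)\ge0$. Keeping $m$ fixed, we find
$$\dot{\mathcal P}=-\int e^{-nx}h\,s\,j(m)\,dx,\qquad\dot\rho(x)=-\rho(x)\int_0^x\omega h .$$
Both $\dot\rho$ and $m-\chi$ are nonnegative for $x<0$ and nonpositive for $x>0$. Thus $\dot\rho\,(m-\chi)\ge0$, and
$$\dot{\mathcal V}\ge-\int e^{-nx}h\rho\,(m-\chi)\,dx\ge-\int e^{-nx}h\rho\,m\,dx .$$

Now (3.1) gives $\int e^{-nx}h\,(s\,j(m)-nLm)\,dx\le0$. By (3.4), $h=0$ a.e. So $u=\bar u$, and $\tau=0$ on $(x_1,x_2)$. ∎

### 3.3. The endpoints

In the next lemma all limits are taken from inside $I$. The angle $\theta$ has a limit at each finite endpoint, because $m$ has locally bounded variation.

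**Lemma 10.**

1. *At $x_-$, either $\theta\to0$, or else $\lim\theta\in(0,\pi)$, $c\to1$ and $\lim Y\ge0$.*
2. *If $\theta\to0$ or $\theta\to\pi$ at a finite endpoint, then $Y\sin^n\theta\to0$ there.*
3. *If $x_+<\infty$, then $\lim_{x\to x_+}Y\sin^n\theta\le0$.*

*Proof.* We cannot have $\theta\to\pi$ at $x_-$. Otherwise, replacing $m$ by $1$ on $(x_-,\infty)$ would increase $\mathcal V$ and strictly decrease $\mathcal P$.

*Endpoints with $\theta\to0$ or $\pi$.* We have
$$Y\sin^n\theta=(L-uc)\sin^n\theta-s\cos\theta\sin^{n-1}\theta .$$
This proves assertion 2 when $n>1$.

When $n=1$ we must show that $s\to0$. In this case (3.2) shows that $c$ is Lipschitz up to the endpoint. Suppose $\lim s>0$. Then near the endpoint $m'$ is bounded, and $\sqrt{m'^2+j(m)^2/u^2}\ge|m'|+\delta$ for some $\delta>0$.

Replace $m$ by its limiting value on the part of $I$ within distance $\varepsilon$ of the endpoint. Counting the new jump, this decreases $\mathcal P$ by at least a fixed positive multiple of $\varepsilon$. It changes $\mathcal V$ by $O(\varepsilon^2)$. A multiple of $\zeta_0$ restores $\mathcal V$ at cost $O(\varepsilon^2)$, contradicting optimality.

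*Finite endpoints with $\lim\theta\in(0,\pi)$.* A one-sided neighborhood of the endpoint is regular, so $c$ has a limit. If the endpoint lies in $O$, the limit is $\pm1$ by the maximality of $I$. Otherwise $m$ jumps there, and by Lemma 8 the limit is the sign of the jump. In both cases $s\to0$ and $Z\to0$, so $uc'\to-n\lim Y$.

Suppose $c\to1$. Since $c\le1$, we get $\lim Y\ge0$ at $x_-$ and $\lim Y\le0$ at $x_+$. It remains to exclude $c\to-1$.

Near a point of a regular interval where $c=-1$, equation (3.2) gives $c'\le-n+o(1)$. Since $c\ge-1$, this cannot happen at the left end of a regular interval. That excludes $x_-$, and also $x_+$ if $x_+\in O$.

The remaining possibility is that $m$ jumps at $x_+$ from some $m_0\in(0,1)$ down to $0$. Then $x_+<b$. On $(x_+,x_++\varepsilon)$, add to $m$ the function
$$\ell(x)=m_0\big(1-(x-x_+)/\varepsilon\big).$$
For small $\varepsilon$ the result is a profile with larger $\mathcal V$. Removing the jump saves $m_0e^{-nx_+}$. Since $j$ is subadditive, the added cost is at most
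$$\int_{x_+}^{x_++\varepsilon}e^{-nx}\sqrt{\frac{m_0^2}{\varepsilon^2}+\frac{j(\ell)^2}{u^2}}\,dx=m_0e^{-nx_+}\Big(1-\frac{n\varepsilon}2\Big)+O(\varepsilon^2).$$
This contradicts optimality. ∎

## 4. Two monotone quantities

All computations in this section take place on $I$. Put $W=\sin^n\theta$. By (3.2) and (3.3),

$$\frac{W'}W=\frac{ncZ}{us^2},\qquad L'=(\beta-1)L,\qquad Z'=\frac{c\cot\theta}{us}(Z+nY)-\frac c{u\sin^2\theta}=\frac{W'}WY-\frac cu .$$

Substitute these into $DY=(L'-Z'-uc')\,dx-c\,Du$, and use $L-uc=Y+Z$. We obtain the flux identity

$$D(WY)=W\big[(n-1+\beta)Y+\beta Z\big]dx+Wc\,\tau .\tag{4.1}$$

Two terms can have the wrong sign: $c\,\tau$ where $c<0$, and $\beta Z$ where $\theta>\pi/2$. We use one quantity for each.

**The first quantity.** Put
$$F=\frac{WY}u=\frac{W(L-Z)}u-Wc .$$
By the chain rule for $BV$ functions,
$$D(1/u)=-u^{-2}(u^{-1}-u+\omega)\,dx+\tilde\tau,\qquad\tilde\tau=\frac{\tau}{u(x-)\,u(x+)}\ge0 .$$
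The functions $W(L-Z)$ and $Wc$ are locally Lipschitz. So the computation leading to (4.1) also gives
$$DF=\Big[(n-u^{-2})F+\frac{\beta WZ}u\Big]dx+W(L-Z)\,\tilde\tau .$$
**By Lemma 9, the last term is nonnegative.** Where $c\le0$, we have $Z=L-uc-Y\ge-Y$. Hence

$$DF\ge(n-u^{-2})F\,dx\quad\text{on intervals where }Z\ge0,\tag{4.2}$$
$$DF\ge(n-u^{-2}-\beta)F\,dx\quad\text{on intervals where }c\le0.\tag{4.3}$$

**The second quantity.** For $0\le c<1$ define
$$q(c)=(1-c^2)^{-n/2}\int_c^1(1-t^2)^{n/2}\,dt,\qquad\kappa(c)=1+q'(c)=\frac{nc\,q(c)}{1-c^2}.$$
Then $0<q\le1-c$, and $0<\kappa\le n$ for $c>0$.

On an interval where $c>0$ we have $(W'/W)\,\omega q=\beta\kappa Z$ and $\omega\,q'(c)\,c'=\beta(1-\kappa)(Z+nY)$. Therefore
$$D(W\omega q)=W\big[\beta Z+n\beta(1-\kappa)Y+(n-1)(1-\beta)\,\omega q\big]dx-Wq\,\sigma .$$
Subtracting this from (4.1) cancels the term $\beta Z$:
$$D\big(W(Y-\omega q)\big)=W\big[(n-1)(1-\beta)(Y-\omega q)+n\beta\kappa Y\big]dx+W(c\,\tau+q\,\sigma).$$
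Put
$$G=\rho^{n-1}W\,\big(Y-\omega\,q(c)\big).$$
Since $\rho'=(\beta-1)\rho$, we conclude that

$$DG=n\beta\kappa\,G\,dx+\rho^{n-1}W\big(n\beta\kappa\,\omega q\,dx+c\,\tau+q\,\sigma\big)\qquad\text{where }c>0.\tag{4.4}$$

All three measures in parentheses are nonnegative.

We use Gronwall's lemma in the following form: if $Df\ge gf\,dx$ with $g$ locally bounded, then $f\exp(-\int g)$ is nondecreasing. The coefficients of $F$ and $G$ in (4.2)–(4.4) are bounded on bounded subsets of $I$.

### Proof of Proposition 7

*Step 1: $c>0$ near $x_-$, $\Lambda>0$, and $G(x_-+)\ge0$.*

Suppose first that $\theta\to0$ at $x_-$. By Lemma 10, $F\to0$ there. Also $Z>0$ near $x_-$. So (4.2) gives $Y\ge0$ near $x_-$, and then (3.2) shows that $c$ is strictly decreasing there.

By (3.3), $c$ is positive at points arbitrarily close to $x_-$. Hence $c>0$ near $x_-$. It follows that $L=Y+Z+uc>0$, and Lemma 10 gives $G(x_-+)=0$.

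In the other case of Lemma 10(1), we have $c\to1$, $Z\to0$, $q(c)\to0$ and $\lim Y\ge0$. All three claims follow directly.

*Step 2: monotonicity while $c>0$.*

Let $(x_-,x_*)$ be the maximal initial subinterval of $I$ on which $c>0$. By (4.4), $G$ is nonnegative and nondecreasing on it.

If $G\equiv0$ there, then (4.4) forces $\omega=0$ and $\tau=0$ on $(x_-,x_*)$. This is the conclusion of the proposition. Otherwise $G\ge\delta>0$ near $x_*$, and we derive a contradiction.

*Step 3: the case $x_*=x_+$.*

If $x_+<\infty$, then $G\le\rho^{n-1}WY$ contradicts Lemma 10(3).

If $x_+=\infty$, then $n>1$ and $\rho\to0$ by assumption. Since $W|Z|\le1$ and $c>0$, we get $G\le\rho^{n-1}(\Lambda\rho+1)\to0$. This is again a contradiction.

*Step 4: the case $x_*<x_+$.*

Here $c(x_*)=0$. So $Y$ is continuous at $x_*$, and $Y(x_*)>0$. Rewrite (3.2) as
$$c'=c-\frac{L+(n-1)Y}u .$$
Since $L>0$, the function $c$ is negative immediately after $x_*$. As long as $c<0$, inequality (4.3) keeps $F$, and hence $Y$, positive. Thus $c'\le c$.

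It follows that $c<0$ on all of $(x_*,x_+)$, and that $|c|$ grows at least exponentially. Since $|c|<1$, the endpoint $x_+$ is finite. Then (4.3) bounds $F$ below by a positive constant on $(x_*,x_+)$. This contradicts Lemma 10(3). ∎

## 5. Proofs of the theorems

**Proposition 11.** *For every geometry $u$ and every profile $m$, if $\mathcal V(u,m)\ge0$ then $\mathcal P(u,m)\ge1$.*

*Proof.* Suppose that $\mathcal V(u,m)\ge0$ and $\mathcal P(u,m)<1$. We make three reductions.

First, we may assume $b<\infty$. Indeed, setting $m=1$ beyond a large $b'$ does not decrease $\mathcal V$, and adds at most $e^{-nb'}$ to $\mathcal P$.

Second, we may assume $\mathcal V>0$. By (2.6), $m$ is not $\{0,1\}$-valued. So replacing $m$ by $m+\delta m(1-m)$ strictly increases $\mathcal V$. It multiplies $\mathcal P$ by at most $1+\delta$, because $j(m)/m$ is nonincreasing.

Third, we may assume $\omega>0$ everywhere. Let $K$ be a Lipschitz constant, uniform in $x$, for $t\mapsto(n-1)(1-t/u)\,t$ on $[0,1+\sup\omega]$. For small $\varepsilon$, replacing $\omega$ by $\omega+\varepsilon e^{-Kx}$ preserves (2.3), (2.4) and $\mathcal V>0$. It leaves $\mathcal P$ unchanged.

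Now take a finite $u_{\max}\ge\max\{\sup u,\,1+\sup\omega\}$. Minimize $\mathcal P(\tilde u,\tilde m)$ over geometries $\tilde u\ge u$ and profiles $\tilde m$ with $\mathcal V(\tilde u,\tilde m)\ge0$.

Along a minimizing sequence both functions are bounded in $BV$; for $\tilde u$ this follows from (2.3). So a subsequence converges almost everywhere. Conditions (2.3), (2.4) and $\mathcal V\ge0$ pass to the limit. The functional $\mathcal P$ is lower semicontinuous, by the analogue of (2.1) and Fatou's lemma.

The limit is an optimal pair with $\mathcal P<1$, so its profile is not $\chi$. Since $\omega>0$, this contradicts Proposition 7. ∎

### Proof of Theorem 2

We may assume $P(E)<\infty$. By Lemma 6, it suffices to prove each statement for the functional $\mathcal A$ and functions $m(r)$, with volume $\int Am\,dr$.

**(a)** Replace $\psi$ by $\psi+\varepsilon e^{Kr}$, where $K>0$ is so large that $\varphi^ne^{Kr}$ increases on $[r_0,r_1]$. Then (H1)–(H3) still hold, and $A'/A$ has a positive lower bound on $(r_0,r_1)$.

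Fix $R'\in(r_0,R)$. For small $\varepsilon$, the volume hypothesis holds for the new measure with $R'$ in place of $R$. Proposition 11 and (2.5) give $\mathcal A(m)\ge A(R')$ for the new measure. Let $\varepsilon\to0$, and then $R'\to R$.

**(b)** Since $\psi$ is nondecreasing and $\varphi(0+)=0$, we have $A(0+)=0$. Since $\int Am\,dr<\infty$, there are continuity points $r_1\to\infty$ of $m$ with $A(r_1)m(r_1)\to0$.

Set $m=1$ on $(0,r_0)$ and $m=0$ on $(r_1,\infty)$. This adds at most $A(r_0)+A(r_1)m(r_1)$ to $\mathcal A(m)$. The volumes converge as $r_0\to0$ and $r_1\to\infty$. Applying (a) with any $R'<R$, and then letting $R'\to R$, we obtain

$$\mathcal A(m)\ge A(R)\quad\text{whenever}\quad\int_0^\infty Am\,dr=\mu(B_R).\tag{5.1}$$

**(c)** Suppose equality holds in (5.1). We first show that $m$ vanishes for large $r$. If $m$ is $\{0,1\}$-valued this is clear: it has finite volume and only finitely many jumps in $(1,\infty)$.

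Otherwise, a smooth perturbation on a fixed regular interval restores any small loss of volume $v$ at cost at most $Cv$. Let $v(r)=\int_r^\infty Am$, and let $p(r)$ be the part of $\mathcal A(m)$ carried by $(r,\infty)$. Define $t(r)$ by $\mu(B_{t(r)})=v(r)$, so that $v\le tA(t)$.

For a.e. large $r$ with $v(r)>0$, we have
$$p(r)\le A(r)m(r)+Cv(r),\qquad A(t(r))\le p(r)+A(r)m(r).$$
The first inequality follows by truncating $m$ at $r$ and restoring the volume. The second is (5.1) for $m1_{(r,\infty)}$. Since $A(r)m(r)=-A(t)\,t'$, they give $1-Ct\le-2t'$. As $t\to0$, it follows that $t$ vanishes at a finite radius.

Now use (2.2), which is permitted because $\varphi'>0$. Choose $a$ to correspond to a radius beyond both $R$ and the support of $m$, and take $b=u_{\max}=\infty$. By Proposition 11, the pair $(u_0,m)$ is optimal. Moreover $\rho_{u_0}=\varphi/\varphi(R)\to0$ as $x\to\infty$.

If $m\ne\chi$, Proposition 7 gives an interval on which $\psi'=0$ and (H3) is an equality. On that interval $\varphi'^2-\varphi\varphi''=1$, which is excluded. Hence $m=1_{(0,R)}$ a.e. as a function of $r$, and $E=B_R$ up to a null set. ∎

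### Proof of Theorem 1

We have $\Delta\psi=\varphi^{-n}(\varphi^n\psi')'$, and $\varphi^n\psi'$ vanishes at the pole. So (H2) holds, and Theorem 2(b) gives (2)⇒(3). The implication (3)⇒(1) is immediate.

For (1)⇒(2), use the volume coordinate $v=\mu(B_r)$. Let $f$ be a smooth function on $\Sigma=\mathbb S^n$ with mean zero. The set $E_\varepsilon=\{v<\mu(B_R)+\varepsilon f\}$ has the same volume as $B_R$, and

$$P(E_\varepsilon)=\int_\Sigma\sqrt{A^2+\varepsilon^2\varphi^{-2}|\nabla f|^2}\,d\nu,\tag{5.2}$$

where $A$ and $\varphi$ are evaluated on the graph. Since $d^2A/dv^2=(\log A)''/A$,

$$P(E_\varepsilon)=A(R)+\frac{\varepsilon^2}{2A(R)}\int_\Sigma\Big(\frac{|\nabla f|^2}{\varphi(R)^2}+(\log A)''(R)\,f^2\Big)d\nu+o(\varepsilon^2).\tag{5.3}$$

A first spherical harmonic satisfies $\int|\nabla f|^2=n\int f^2$, which gives (2). ∎

## 6. The corollaries and sharpness

Corollary 3 is the case $\psi=0$ of Theorem 1.

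For the cones, let $\Sigma=\mathcal C\cap\mathbb S^{N-1}$, and let $\nu$ be the probability measure proportional to $w\,d\mathcal H^{N-1}$. We check $\mathrm{LG}_n$ for $n=N+\alpha-1$. If $n=1$, then $\Sigma$ is the unit circle or an arc of length at most $\pi$, and the claim is immediate.

For $n>1$ we use the weighted Lévy–Gromov theorem ([Mi]; see [CM] for sets of finite perimeter). It states that a compact connected manifold, with empty or convex boundary and a smooth positive probability density, satisfies $\mathrm{LG}_n$ if its $n$-dimensional Bakry–Émery tensor is at least $n-1$.

Suppose $\alpha>0$ and $z=w^{1/\alpha}$ is smooth. Concavity and homogeneity give $\nabla_\Sigma^2z+z\,g_\Sigma\le0$. The Bakry–Émery tensor is therefore
$$(N-2)\,g_\Sigma-\alpha\,\frac{\nabla_\Sigma^2z}z\ge(n-1)\,g_\Sigma .$$
For $\alpha=0$ the same bound is trivial.

In general, if $\Sigma$ is not the whole sphere, exhaust it by compact smooth convex domains $\Sigma_i$. On each $\Sigma_i$, approximate $z$ uniformly by smooth averages over small rotations; these are again concave and homogeneous. This gives
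$$P_\nu(X)\ge\nu(\Sigma_i)\,j\big(\nu(X\cap\Sigma_i)/\nu(\Sigma_i)\big),$$
and $\mathrm{LG}_n$ follows as $i\to\infty$.

*Proof of Corollary 4.* Take $\varphi=r$. Then $r^n\psi'$ is nonnegative and nondecreasing, and $(\log A)''+n/r^2=\psi''\ge0$. Apply Theorem 2. ∎

*Proof of Corollary 5.* Put $\gamma=l+1-k$ and $r=|x|^\gamma/\gamma$. Up to a common constant factor, the weighted volume and perimeter become those of $M$ with
$$\varphi=\gamma r,\qquad A=\varphi^{(k+n)/\gamma},\qquad\psi=\Big(\frac{k+n}\gamma-n\Big)\log\varphi .$$
Hypothesis (H1) holds. Hypothesis (H2) is equivalent to $n\gamma\le k+n$, and (H3) to $\gamma(k+n)\le n$. Both are equalities only when $k=l=0$. Apply Theorem 2.

Now suppose $\mathcal C$ and $w$ are invariant under translations in a unit direction $e$. Integration by parts in that direction shows that $f=x\cdot e$ satisfies $\int f\,d\nu=0$ and $\int f^2\,d\nu=1/(n+1)$. Since $|\nabla f|^2=1-f^2$ on $\Sigma$, we get $\int|\nabla f|^2\,d\nu=n\int f^2\,d\nu$. By (5.3), condition (H3) is then necessary. ∎

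Finally, we show that an increasing density is not enough in Theorem 1.

**Proposition 12.** *For every integer $n\ge1$, there are a smooth complete rotationally symmetric metric and a smooth radial density on $\mathbb R^{n+1}$ such that $\psi'\ge0$, $A'>0$ and all centered spheres are stable, but $B_1$ is not isoperimetric.*

*Proof.* A spherical cap larger than a hemisphere has first Dirichlet eigenvalue less than $n$. Extend its positive eigenfunction to a smooth function $f$ on $\mathbb S^n$ that has mean zero and is negative outside the closed cap. Choose $K>1$ so large that
$$Q=K^2\int_{\{f>0\}}(|\nabla f|^2-nf^2)\,d\nu+\int_{\{f<0\}}(|\nabla f|^2-nf^2)\,d\nu<0 .$$

For $\delta>0$, let $K_\delta(r)$ be smooth and nondecreasing, equal to $1$ for $r\le1$ and to $K$ for $r\ge1+\delta$. Let $\eta$ be a smooth cutoff with values in $[0,1]$, equal to $1$ for $r\le1+\frac1{4K^2}$ and to $0$ for $r\ge1+\frac1{2K^2}$.

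Put $A=r^n$ for $r\le1$. Continue $A$, and define $\varphi$ and $\psi$, by
$$(\log A)''=-n\eta K_\delta^2A^{-2/n},\qquad\varphi=A^{1/n}/K_\delta,\qquad\psi=n\log K_\delta .$$
Then $\psi'\ge0$, and $(\log A)'\ge n/2$ for $r\ge1$. Hypothesis (H3) holds, so all centered spheres are stable by (5.3).

In the limit $\delta=0$, the function $A$ is $C^1$ and piecewise $C^2$. At $r=1$, the functions $\varphi^{-2}$ and $-(\log A)''/n$ both have left limit $1$ and right limit $K^2$. So for $R=1$, the integral (5.2) equals $1+\varepsilon^2Q/2+o(\varepsilon^2)$.

Fix $\varepsilon$ for which this is less than $1$. By dominated convergence, $P(E_\varepsilon)<1=P(B_1)$ also holds for small $\delta>0$. ∎
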